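\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\xv}{\mathbf x}
\newcommand{\sv}{\mathbf s}
\newcommand{\Av}{\mathbf A}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\sG}{\mathsf G}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Tr}{Tr}
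\DeclareMathOperator{\tr}{tr}

\title{Kinetic limit for Schr\"odinger operators with random Aharonov-Bohm fluxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a planar quantum particle moving among ideal Aharonov-Bohm fluxes placed at the points of a Poisson process of density $\rho$. We prove that, on space and time scales $1/\rho$ with $\rho\to0$, its averaged phase-space distribution solves the linear Boltzmann equation proposed by Shelankov in 1998. The collision kernel is the full, non-integrable Aharonov-Bohm cross-section, and the Lorentz force of the mean field is replaced by the Iordanskii force. The result holds for all initial states and all kinetic times. The vector potential is not truncated and the fluxes need not be small.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

An ideal solenoid exerts no classical force on a charge, and yet it scatters it \cite{AB59}. Macroscopic numbers of such scatterers occur in several physical systems: the vortices of a superconductor above an electron gas, a gas of heavy anyons seen by a tracer particle, the vortices of a superfluid seen by a phonon. The model for all of them is the operator
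\begin{equation}\label{eq:H}
H=(-i\nabla+\Av)^2,\qquad \operatorname{curl}\Av=2\pi\sum_n\alpha_n\,\delta(\xv-\xv_n),
\end{equation}
in $L^2(\R^2)$, and a basic question is how a particle is transported through the array.

For finitely many Aharonov-Bohm (AB) fluxes the theory is well developed. One flux can be solved explicitly \cite{AT98,Ru83}. For $N$ fluxes, Correggi and Fermi \cite{CF} classified the self-adjoint realizations of \eqref{eq:H} and proved that the wave operators exist and are complete, so that the particle is eventually free. For infinite random arrays there are rigorous results on the spectrum and on Lifshitz tails \cite{MN}, and the density of states has been compared with the mean field approximation in \cite{DFO95}.

Transport through an infinite array has been studied at a heuristic level, and two features make it delicate. First, the AB cross-section at wave number $k$,
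\begin{equation}\label{eq:cross}
\frac{\dd\sigma}{\dd\theta}=\frac{\sin^2\pi\alpha}{2\pi k\,\sin^2(\theta/2)},
\end{equation}
is not integrable. Second, it is even in $\theta$, so it seems to produce no Hall effect. Whether a flux line nevertheless exerts a transverse force, named after Iordanskii, was the subject of a long debate \cite{NH95,So97,TAN96}. Shelankov \cite{Sh98} proposed a Boltzmann equation containing both \eqref{eq:cross} and such a force, and supported it by a paraxial calculation \cite{Sh00}. In the paraxial approximation the wave never turns back, so the question of recollisions does not arise.

The linear Boltzmann equation has been derived from the Schr\"odinger equation at weak coupling \cite{Sp77,EY00,He22} and, for small short-range potentials, at low density \cite{EE05,Mi23}. Non-integrable kernels were obtained in \cite{Go12} for potentials that are also random in time. None of these results covers \eqref{eq:H}. The derivations for static media expand around the free evolution and use that the particle undergoes finitely many collisions in a unit of kinetic time. Here there are infinitely many, and each flux changes the phase of the wave by a quantity of order one at arbitrarily large distances.

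In this work we prove that Shelankov's equation is the low density limit of the dynamics generated by \eqref{eq:H}. The proof uses no graph expansion. It relies on the long-range phases, which destroy the correlations between the wave and the fluxes it is about to meet.

\subsection{The model: a Poisson gas of Aharonov-Bohm fluxes}

Let $\{\xv_n\}$ be a Poisson process of density $\rho$ in $\R^2$. The intensities $\alpha_n$ are independent and identically distributed, and take finitely many values in $(0,1)$; integer parts can be gauged away. We write $\mathfrak p_\alpha$ for the probability of the value $\alpha$ and $\langle\,\cdot\,\rangle$ for the corresponding average. Identical fluxes are the main example.

Let $\Av$ be any potential which is smooth and curl-free away from the fluxes, and which differs near each $\xv_n$ from $\alpha_n(\xv-\xv_n)^\perp/|\xv-\xv_n|^2$ by a smooth field. One exists by the Mittag-Leffler theorem, and any two are gauge equivalent. From now on $H$ is the Friedrichs realization of \eqref{eq:H}.

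The kinetic momentum $\mathbf P=-i\nabla+\Av$ generates the unitary translations
\[
(T_\sv\psi)(\xv)=e^{i\int_{\xv}^{\xv+\sv}\Av}\,\psi(\xv+\sv),
\]
where line integrals are taken along segments. Given a normalized $\psi_0\in L^2(\R^2)$, we set
\[
\psi^\rho(t)=e^{-itH/\rho}\big(e^{-i\int_{\mathbf 0}^{\xv}\Av}\,\psi_0\big).
\]
The phase factor makes the initial condition independent of the gauge.

\subsection{Heuristic derivation of the kinetic equation}

At fixed energy, the scattering matrix of one flux acts on $L^2(S^1,\dd\theta/2\pi)$ as
\begin{equation}\label{eq:S}
S_\alpha e^{il\theta}=e^{-i\pi\alpha}e^{il\theta}\quad(l\geq0),\qquad S_\alpha e^{il\theta}=e^{i\pi\alpha}e^{il\theta}\quad(l<0).
\end{equation}
Suppose that each flux is hit by an incoherent mixture of plane waves with angular density $f$. Then it changes an observable $F(\theta)$ at a rate proportional to $\Tr f(S_\alpha^*FS_\alpha-F)$. For $F=e^{im\theta}$, the operator in brackets acts only on the $|m|$ channels which $F$ moves across $l=-\frac12$. Hence, for smooth $F$,
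\begin{equation}\label{eq:coll}
\Tr f\,(S_\alpha^*FS_\alpha-F)=\frac12\int\frac{\dd\theta}{2\pi}\,f\,\mathcal L_\alpha F,\qquad
\mathcal L_\alpha e^{im\theta}=2|m|\big(e^{2\pi i\alpha\operatorname{sgn}m}-1\big)e^{im\theta}.
\end{equation}
The averaged operator
\[
\mathcal L=\langle\mathcal L_\alpha\rangle=2\langle\sin2\pi\alpha\rangle\,\partial_\theta-4\langle\sin^2\pi\alpha\rangle\,|\partial_\theta|
\]
generates a Cauchy process with drift $\Theta_t$ on the circle, which we start at $0$. Writing $\boldsymbol\xi=k(\cos\theta,\sin\theta)$, we are led to
\begin{equation}\label{eq:Boltz}
\partial_tf+2\boldsymbol\xi\cdot\nabla f+2\langle\sin2\pi\alpha\rangle\,\partial_\theta f
=2\langle\sin^2\pi\alpha\rangle\ \mathrm{p.v.}\!\int\frac{\dd\theta'}{2\pi}\,\frac{f(\theta')-f(\theta)}{\sin^2\frac{\theta-\theta'}2}.
\end{equation}
This is the equation of \cite{Sh98} in our units. The difficulty is to justify the assumption on the incoming wave.

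\subsection{Main results}

Let $\boldsymbol\Xi_0$ have law $|\widehat\psi_0(\boldsymbol\xi)|^2\dd\boldsymbol\xi/(2\pi)^2$ and be independent of $\Theta$. Let $\boldsymbol\Xi_t$ be $\boldsymbol\Xi_0$ rotated by $\Theta_t$, and let $\mathbf R_t=2\int_0^t\boldsymbol\Xi_{t'}\dd t'$. The law of $(\mathbf R_t,\boldsymbol\Xi_t)$ solves \eqref{eq:Boltz}.

\begin{theorem}[Kinetic limit]\label{thm:main}
For every normalized $\psi_0\in L^2(\R^2)$, every $t\geq0$ and all $\mathbf q,\sv\in\R^2$,
\[
\lim_{\rho\to0}\E\,\big\langle\psi^\rho(t),\,e^{i\rho\,\mathbf q\cdot\xv}\,T_\sv\,\psi^\rho(t)\big\rangle=\E\,e^{i(\mathbf q\cdot\mathbf R_t+\sv\cdot\boldsymbol\Xi_t)} .
\]
\end{theorem}

Up to a phase tending to $1$, the left-hand side is the Fourier transform of the averaged gauge-invariant Wigner function in the variables $(\rho\xv,\mathbf P)$. In particular, the rescaled position converges in law to $\mathbf R_t$.

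\begin{remark}[Mean field and Hall angle]
Take identical fluxes. The mean field $2\pi\alpha\rho$ would rotate the momentum at the rate $4\pi\alpha$ in kinetic time, with no damping. In complex notation the limit process satisfies instead
\[
\E[\boldsymbol\Xi_t\,|\,\boldsymbol\Xi_0]=e^{-2(1-e^{2\pi i\alpha})t}\,\boldsymbol\Xi_0 .
\]
The effective field is therefore $\rho\sin2\pi\alpha$, and the mean field approximation is correct only to first order in $\alpha$. At energy $E$, the Green-Kubo formula for the limit process gives the longitudinal coefficient $E/2$, independent of $\alpha$, and a Hall angle with tangent $\cot\pi\alpha$, as predicted in \cite{Sh98}.
\end{remark}

\begin{remark}[Scope]
The theorem concerns the average over the fluxes and gives no rate of convergence. We do not treat the singular realizations of \cite{CF}.
\end{remark}

\begin{remark}[Strategy]
We work at fixed energy on a large cylinder, and measure all errors by counting singular values. In this sense a thin layer of fluxes acts as a sequence of phase screens (\S\ref{sec:amp}). Averaging over the screens is a compact operation (\S\ref{sec:avg}). We deduce that the wave does not return to its starting point, and that the multiple scattering series obeys a ladder identity (\S\ref{sec:series}). This identifies the wave which hits a typical flux (\S\ref{sec:chaos}).

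The phase screens come from \cite{Sh98,Sh00}. We also use impedance maps as in domain decomposition \cite{De91}, the usual cavity identities for resolvents, and an enhanced dissipation argument in the spirit of \cite{CKRZ08}.
\end{remark}

\section{Proofs}

\subsection{The problem on a cylinder}\label{sec:cyl}

Set $L=1/\rho$ and $\mathbb T=\R/L\mathbb Z$. We place the Poisson fluxes $(x_j,y_j)$ on $\R\times\mathbb T$, choose the holonomy of the circle $x=0$ uniformly and independently, and still call the operator $H$. The model is translation invariant in law. The abscissae $x_j$ form a Poisson process of rate one, and the ordinates $y_j$ are independent and uniform. We write $\hat x=\rho x$.

Let $\psi_0\in C_c^\infty(\R^2)$ and $0\leq h_0\in C_c^\infty(\R)$, and define
\[
D=\int\dd\mathbf w\;h_0(\rho w_1)\,|\psi_{\mathbf w}\rangle\langle\psi_{\mathbf w}|,\qquad
\psi_{\mathbf w}(\xv)=e^{-i\int_{\mathbf w}^{\xv}\Av}\psi_0(\xv-\mathbf w).
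\]
By Schur's test $D$ is bounded, and we normalize $h_0$ so that $0\leq D\leq1$. The operator $D$ is \emph{local}: its kernel has bounded range and depends only on the connection within a bounded distance. Let $f_t(\hat x,\boldsymbol\xi)$ solve \eqref{eq:Boltz} with $f_0=h_0(\hat x)|\widehat\psi_0(\boldsymbol\xi)|^2$.

\begin{proposition}[Kinetic limit on the cylinder]\label{pro:cyl}
Let $\varphi\in C_c^\infty(\R)$, let $\beta\in C_c^\infty((0,\infty))$ be real, and set $B=\beta(H)\varphi(\rho x)T_\sv\beta(H)$. Then for all $t\geq0$,
\[
g_\rho(t):=\rho^2\,\E\Tr\big(Be^{-itH/\rho}De^{itH/\rho}\big)\ \longrightarrow\ \int\frac{\dd\hat x\,\dd\boldsymbol\xi}{(2\pi)^2}\,\varphi(\hat x)\,\beta(|\boldsymbol\xi|^2)^2e^{i\sv\cdot\boldsymbol\xi}f_t .
\]
\end{proposition}

We shall use the unit propagation speed of $\cos(t\sqrt H)$. It implies the following \emph{locality principle}. If $H$ coincides, in a suitable gauge, with a fixed operator $H'$ on discs of diverging radius, then $F(H)g\to F(H')g$ for bounded continuous $F$ and compactly supported $g\in L^2$.

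Fix $\lambda>0$ and a compact interval $I\subset(0,\infty)$, and put
\[
\eta=\lambda\rho/2,\qquad z=E+i\eta,\qquad E=k^2\in I .
\]
Until the end of \S\ref{sec:series}, and in all normalized traces, $\E$ includes the uniform average over $E\in I$. We fix a sequence $\rho\to0$ and take limits along a free ultrafilter. The final answer will depend on neither.

Consider families $X=(X_\rho)$ of random operators of rank at most $CL$, up to modifications on events of vanishing probability. Let
\[
d_X(s)=\lim\rho\,\E\,\#\{\text{singular values of }X_\rho\text{ larger than }s\}.
\]
We call $X$ \emph{tame} if $d_X(s)\to0$ as $s\to\infty$, and \emph{null} if $d_X\equiv0$. Modulo null families, tame families are measurable operators affiliated with the tracial ultraproduct, with distribution function $d_X$. They have norms $\|X\|_r^r=r\int s^{r-1}d_X(s)\dd s$ and a trace, which equals $\tr X=\lim\rho\,\E\Tr X_\rho$ on uniformly bounded families. Uniformly bounded families of any rank act on them by multiplication.

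We use the following standard facts \cite{FK86}. The triangle and H\"older inequalities hold. Sums and products are continuous for convergence \emph{in measure}, that is, $d_{X_n-X}(s)\to0$ for all $s>0$. Under uniform bounds on norm and rank, convergence in measure implies convergence in $\|\cdot\|_2$. Finally, Fatou's inequality holds:
\begin{equation}\label{eq:Fatou}
\|X\|_r^r\leq\lim\rho\,\E\Tr|X_\rho|^r .
\end{equation}
Errors of order $\rho^\infty$ are omitted.

\subsection{Amplitudes and ballistic propagation}\label{sec:amp}

We identify sections over different circles by horizontal parallel transport, and write $u'=\partial_xu$. Let $\pi_x$ be the covariant momentum along the circle at $x$. Its spectrum is a coset of $2\pi\rho\mathbb Z$, and it changes only at the $x_j$. Between fluxes, $H=-\partial_x^2+\pi_x^2$.

Let $p(\kappa)=\sqrt{E-\kappa^2}$ for $|\kappa|<k$, and $p(\kappa)=1$ otherwise. Let $\Pi=\one_{\{|\kappa|<k\}}$. A \emph{cutoff} is a function $\chi(\kappa/k)$ with $\chi\in C_c^\infty((-1,1))$. Functions of $\kappa$ are evaluated at $\pi_x$ for the relevant circle. The right- and left-going amplitudes of $u$ are
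\[
a^\pm=\tfrac12\big(p^{1/2}u\mp ip^{-1/2}u'\big),\qquad\|a^+\|^2-\|a^-\|^2=\operatorname{Im}\langle u,u'\rangle .
\]

A \emph{region} $\Omega$ is a part of the cylinder bounded by one or two circles. The incoming amplitudes are $a^+$ on its left boundary and $a^-$ on its right boundary; the other two are outgoing. By the Lax-Milgram theorem, the equation $(H-z)u=2\sqrt\eta\,\phi$ has a unique solution in $\Omega$ with prescribed incoming amplitudes. Green's formula shows that
\begin{equation}\label{eq:unitary}
(a^\inn,\phi)\longmapsto(a^\out,\ \phi+i\sqrt\eta\,u)
\end{equation}
is an isometry. It is onto, because the problem at $\bar z$ with prescribed outgoing amplitudes is solvable too.

An \emph{ensemble} is a family of operators $u$, from some Hilbert space to $L^2(\Omega)$, such that for every configuration
\begin{equation}\label{eq:ens}
(H-E)u=\sqrt\eta\,F,\qquad\|F\|+\|\sqrt\eta\,u\|\leq C,\qquad\int_I\|g^*u\|^2\dd E\leq C\|g\|^2\quad(g\in L^2(\Omega)).
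\end{equation}
The main example is the \emph{field} $u=2\sqrt\eta\,(H-z)^{-1}$ on the whole cylinder.

A second example is the solution operator $(a^\inn,\phi)\mapsto u$ of a region, with $p$ replaced by $1$ in the boundary condition. Indeed, in both examples $\|g^*u\|^2=4\operatorname{Im}\langle g,Gg\rangle$, where $G$ is the resolvent at $z$ of a self-adjoint or dissipative operator independent of $E$. This quantity has integral $4\pi\|g\|^2$.

The true solution operator of a region is the second example multiplied on the right by the change of boundary data. By \eqref{eq:unitary} this factor is bounded, apart from the multiplier $p^{-1/2}$, which is bounded plus tame. So statements on convergence in measure pass from ensembles to the true solution operators.

A \emph{test functional} on the circle $x$ is a map $\mathsf t(u)=\int(\phi_1u+\phi_2u')\dd y$, with $|\phi_i|\leq1$ independent of $E$ and supported in an arc of length $4$. Let
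\[
\Lambda(x)=\big(1+\#\{j:|x_j-x|<10\}\big)\big(1+|\log d|\big),
\]
where $d$ is the distance from $x$ to the nearest abscissa other than $x$, truncated at $1$. All moments of $\Lambda$ are bounded, both at a fixed $x$ and at a typical $x_j$.

\begin{lemma}[Local regularity]\label{lem:reg}
Let $u$ be an ensemble and $\mathsf t$ a test functional at distance at least $10$ from $\partial\Omega$. Then $\int_I\|\mathsf t(u)\|^2\dd E\leq C\Lambda(x)^2$. The point values of $u$ obey the same bound without the factor $\Lambda^2$.
\end{lemma}

\begin{proof}
Consider first a single function $u$. Let $\mathfrak n$ be the sum of the $L^2$ norms of $u$ and $Hu$ on the disc of radius $5$ centred at the middle of the arc. Kato's inequality gives $|u|\leq C\mathfrak n$ on the disc of radius $4$. On a flux-free disc of radius $r\leq1$, the integral of $|\mathbf Pu|$ over the middle half of a diameter is at most $C(\sup|u|+r\mathfrak n)$.

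Cover the arc by such segments, with $r$ comparable to the distance from the fluxes, truncated at $1$. There are $O(\Lambda)$ segments with $r\geq d/10$. The others accumulate geometrically at a flux lying on the circle itself, where separation of variables gives $|u|\leq C(r/d)^c\mathfrak n$ for some $c>0$. Hence $|\mathsf t(u)|\leq C\Lambda\mathfrak n$.

By the Hahn-Banach theorem, $\mathsf t(u)=\langle g_1,u\rangle+\langle g_2,Hu\rangle$ with $\|g_i\|\leq C\Lambda$ and $g_i$ independent of $E$. Now apply \eqref{eq:ens}.
\end{proof}

The same covering shows that $(u,u')$ is continuous in $x$ with values in $L^1(\mathbb T)$. Near $\partial\Omega$ the constant depends on the distance from the boundary. Only $O(1)$ fluxes are affected, and their contributions below are null.

For $m\in C_c^\infty(\R)$, the kernel of $m(\pi_x)$ is a Schwartz function of $y-y'$ times the parallel transport. When $x$ crosses $x_j$, it is multiplied by $e^{\pm2\pi i\alpha_j}$ if $y_j$ lies between $y$ and $y'$. The jump is thus a Schwartz kernel restricted to two quadrants. It has bounded trace norm. By a partition of unity and Fourier series, the jump of $\chi a^\pm$ at $x_j$ has the form
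\begin{equation}\label{eq:jump}
\Delta_j=\sum_r\mathsf c_r(E)\,v_{r,j}\,\mathsf t_{r,j}(u),\qquad\sum_r\sup_E|\mathsf c_r|<\infty .
\end{equation}
Here the $v_{r,j}$ are bounded in $L^2(\mathbb T)$ and the $\mathsf t_{r,j}$ are test functionals. Point values of $\chi a^\pm$ have similar expansions, so $\|\chi a^\pm(x)\|_2\leq C$.

Let $\tau^\pm(x,x')$ be the unitary propagators of $\partial_x=\pm ip(\pi_x)$. In this gauge the phase screens are contained in the jumps of $\pi_x$.

\begin{lemma}[Ballistic propagation]\label{lem:ball}
Let $u$ be an ensemble on a region containing the slab $0<x<\eps L$, and let $\chi$ be a cutoff.
\begin{enumerate}[i)]
\item For $0\leq x\leq\eps L$,
\[
\|\chi a^\pm(x)-\tau^\pm(x,0)\chi a^\pm(0)\|_1\leq C\sqrt\eps,\qquad\|\chi\tau^\pm(x,0)-\tau^\pm(x,0)\chi\|_1\leq C\eps .
\]
\item If the distance of the circle $x$ from $\partial\Omega$ diverges, then $Y(1-\Pi)a^\pm(x)$ is null for every bounded family $Y$ of rank at most $CL$.
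\end{enumerate}
\end{lemma}

\begin{proof}
i) Between fluxes, $\partial_x\chi a^+=ip\chi a^++\frac i2\chi p^{-1/2}(H-E)u$. Therefore
\begin{equation}\label{eq:Duh}
\chi a^+(x)=\tau^+(x,0)\chi a^+(0)+\sum_{0<x_j<x}\tau^+(x,x_j)\Delta_j+\frac{i\sqrt\eta}2\int_0^x\tau^+(x,x')\chi p^{-1/2}F(x')\,\dd x' .
\end{equation}
The sum has $\|\cdot\|_1\leq C\eps$ by Lemma \ref{lem:reg}, and the integral has operator norm at most $C\sqrt\eps$. The second bound follows by summing the jumps of $\chi(\pi_x)$. The case of $a^-$ is symmetric.

ii) The modes with $k\leq|\kappa|\leq k+\theta_0$ have rank $O(\theta_0L)$, with $\theta_0$ arbitrary. Next let $m\in C_c^\infty(\{|\kappa|>k\})$ and $q=\sqrt{\kappa^2-E}$. Between fluxes, $b=m(qu-u')$ solves $\partial_xb=-qb+m\sqrt\eta F$. Integrate this over a fixed distance $K$. The jumps and the source are null, so $\|b\|_2\leq Ce^{-cK}$ for every $K$, and $b$ is null. The same holds for $m(qu+u')$, integrating from the right.

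For $|\kappa|>M$, use a flux-free strip around the circle, whose width $d$ is bounded below in probability. For each mode, the ordinary differential equation gives
\[
|u_\kappa(x)|+|u'_\kappa(x)|\leq C_d\,e^{-d|\kappa|/8}\|u_\kappa\|_{L^2}+C_d\sqrt\eta\,\|F_\kappa\|_{L^2}.
\]
The squared Hilbert-Schmidt norm of $u$ on the strip is $O(L)$ on average, by Lemma \ref{lem:reg}. So this part vanishes in measure as $M\to\infty$.
\end{proof}

Since $\Pi-\chi$ can be given arbitrarily small rank, $\Pi\tau^\pm-\tau^\pm\Pi\to0$ in $\|\cdot\|_2$ as $\eps\to0$.

We now look at the field near the fluxes. Fix an intensity $\alpha$, cutoffs $m^\pm$, and a real cutoff $\chi$ equal to $1$ on their supports. For each flux of intensity $\alpha$ in the slab $0<x<\eps L$, consider the incoming amplitude
\begin{equation}\label{eq:Cj}
C_j=(m^+a^+)(x_j-,y_j)+(m^-a^-)(x_j+,y_j),
\end{equation}
where the two fibres are identified by passing above the flux. Let $\cC$ be the operator with rows $C_j$. Let $\cF^+$ and $\cF^-$ have rows
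\[
\delta_{y_j}^*m^+\tau^+(x_j-,0)\chi,\qquad\delta_{y_j}^*m^-\tau^-(x_j+,\eps L)\chi ,
\]
and set $\cF=(\cF^+,\cF^-)$.

Condition on all abscissae and intensities and on the ordinates to the left of $x_j$. The average over $y_j$ then replaces $\delta_{y_j}\delta_{y_j}^*$ by $\rho$ times the identity. Accordingly, we write
\begin{equation}\label{eq:QX}
\cF^*\cF=Q^+\oplus Q^-+X,\qquad Q^+=\rho\sum_j\chi\,\tau^+(x_j-,0)^*|m^+|^2\tau^+(x_j-,0)\chi ,
\end{equation}
with $Q^-$ defined symmetrically. The diagonal blocks $X^{++}$ and $X^{--}$ are sums of martingale differences of bounded trace norm, ordered from the left and from the right respectively. By Lemma \ref{lem:ball},
\begin{equation}\label{eq:Q}
\|Q^\pm\|\leq C\eps,\qquad\|Q^\pm-\eps\mathfrak p_\alpha|m^\pm|^2\|_1\leq C\eps^2 .
\end{equation}

\begin{lemma}[Amplitudes at the fluxes]\label{lem:palm}
We have $\rho\,\E\Tr|\cF|^4\leq C\eps$ and
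\[
\|\cC-\cF^+a^+(0)-\cF^-a^-(\eps L)\|_1\leq C\eps^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $v$ be a bounded vector determined by the fluxes to the left of $x_j$. Then
\begin{equation}\label{eq:avgy}
\E_{y_j}|\delta_{y_j}^*m^+v|^2\leq C\rho .
\end{equation}
So the Gram matrix of the $O(\eps L)$ rows of $\cF^+$ has bounded diagonal and off-diagonal entries of mean square $O(\rho)$. This gives the first bound.

Now apply $\delta_{y_j}^*m^+$ to \eqref{eq:Duh} at $x=x_j-$. The jumps contribute $\sum_r\mathsf c_r\,\mathsf M_r\mathsf T_r$, where $\mathsf T_r$ has rows $\mathsf t_{r,i}(u)$ and
\[
(\mathsf M_r)_{ji}=\one_{\{x_i<x_j\}}\,\delta_{y_j}^*m^+\tau^+(x_j-,x_i)v_{r,i}.
\]
We have $\|\mathsf T_r\|_2\leq C\sqrt\eps$ by Lemma \ref{lem:reg}, and $\|\mathsf M_r\|_2\leq C\eps$ by \eqref{eq:avgy}. The source term is $F$ multiplied on the left by an operator with $O(\eps L)$ rows, each of squared norm $O(\eps)$. Both contributions are $O(\eps^{3/2})$ in $\|\cdot\|_1$. The left-going part is symmetric.
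\end{proof}

\subsection{Averaging over the phase screens}\label{sec:avg}

In this subsection the cylinder has circumference $\ell=\delta L$, and $\delta,b>0$ are fixed. The abscissae $x_j\in[0,bL]$ and the intensities are prescribed, while the ordinates are independent and uniform. We assume
\begin{equation}\label{eq:regular}
\sup_x\big|\#\{x_j\leq x\}-\delta x\big|=o(L),\qquad\sum_{n}\#\{x_j\in[n,n+1]\}^2=O(L).
\end{equation}
A Poisson process of rate $\delta$ satisfies this with probability tending to one.

We replace $p$ by a function $\tilde p(\kappa)=k\tilde p_0(\kappa/k)$, where $\tilde p_0''$ is a strictly negative Schwartz function. We use the gauge in which $\pi_x=-i\partial_y$ on $(0,\ell)$, with a twisted boundary condition. Let $\sigma$ be a propagator across the stretch $[0,bL]$, in either direction, or its inverse. It is a product of free steps $e^{\pm i(x_{j+1}-x_j)\tilde p(\pi)}$ and of multiplications by the screens $g_j^{\pm1}$, where $g_j=e^{2\pi i\alpha_j\one_{\{y>y_j\}}}$.

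Let $\Phi$ be the linear map obtained by averaging $X\mapsto\sigma X\sigma^*$ over the ordinates, and put $e_n=e^{2\pi iny/\ell}$. We call $X$ \emph{windowed} if $X=h(\pi)Xh(\pi)$ for a fixed $h\in C_c^\infty(\R)$. We call it \emph{weakly null} if
\[
\E|\rho\Tr(e_nh(\pi)X)|^2\to0\qquad\text{for all }n\in\mathbb Z,\ h\in C_c^\infty(\R).
\]

\begin{lemma}[Averaging]\label{lem:avg}\mbox{}
\begin{enumerate}[i)]
\item If $X$ is windowed and weakly null, and $\rho\,\E\Tr|X|^2$ is bounded, then $\rho\,\E\Tr|\Phi X|^2\to0$.
\item If $Y=h(\pi)Y$ is uniformly bounded and independent of the ordinates, then $\E|\rho\Tr Y\sigma|^2\to0$.
\item Let $K$ be uniformly bounded, windowed and independent of the ordinates. Let $\cK=\sigma_1K\sigma_2$, where $\sigma_2$ carries a wave away from the circle $x=0$ and $\sigma_1$ brings it back, either through the same stretch or through an independent one. Then $\lim_{n\to\infty}\tr(e_n\cK e_n^*\cK^*)=0$.
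\end{enumerate}
\end{lemma}

\begin{proof}
We first record two facts. Give functions of $\kappa$ the norm $\|\phi\|^2=\ell^{-1}\sum_\kappa|\phi(\kappa)|^2$. Suppose that $\omega$ has bounded derivatives on the support of $h\in C_c^\infty$, and that $|\omega'|\geq c$ or $|\omega''|\geq c$ there. By van der Corput's lemma, $|\langle e^{it\omega}h,h\rangle|\leq C\langle t\rangle^{-1/2}+o(1)$. Schur's test then gives, for fixed $T$,
\begin{equation}\label{eq:decay}
\frac1T\int_0^T|\langle e^{it\omega}h,\phi\rangle|^2\dd t\leq\big(CT^{-1/2}+o(1)\big)\|\phi\|^2 .
\end{equation}
Secondly, suppose that a bounded function $N(x)\geq0$ is Lipschitz, up to jumps of size $o(1)$ at the $x_j$. If its average over $[0,bL]$ is small, then so is its average over the $x_j$. This follows from \eqref{eq:regular} and the Cauchy-Schwarz inequality.

\smallskip
i) Write $X=\sum_ne_n\phi_n(\pi)$ and $\xi_n=2\pi n/\ell$. Only $|\xi_n|\leq C$ occurs, and $\rho\Tr|X|^2=\delta\sum_n\|\phi_n\|^2$. The averaged evolution preserves $n$. In a free step it multiplies $\phi_n$ by $e^{\pm it\omega_n}$, where $\omega_n=\tilde p(\kappa+\xi_n)-\tilde p(\kappa)$. At a flux it convolves $\phi_n$ with a probability measure. In the dual variable $|s|\leq\ell/2$, this is multiplication by
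\[
\gamma_j(s)=1+\frac{|s|}\ell\big(e^{\pm2\pi i\alpha_j\operatorname{sgn}s}-1\big),\qquad|\gamma_j(s)|^2\leq1-c\,\frac{|s|}\ell .
\]
Normalize $\sum_n\|\phi_n\|^2\leq1$, and let $N_K(x)$ be the part of this sum carried by $|s|\leq K$ at position $x$. Summing the losses at the fluxes, we find that the final value of $\sum_n\|\phi_n\|^2$ is at most
\[
\frac{C}{Kb}+\big(\text{average of }N_K\text{ over the }x_j\big).
\]

Since $|\prod_j\gamma_j(s)-1|\leq C|s|$, the convolutions of the probability measures are tight. They dominate the evolution of $|\phi_n|$. Hence, up to a small error, we may cut off $\phi_n$ to a fixed compact set of $\kappa$. Then $N_K$ becomes an integral, over a compact family of $h\in C_c^\infty$, of the quantities $\sum_n|\langle h,\phi_n(x)\rangle|^2$. It remains to show that these are small on average over $x$.

For fixed $n$, we have $\langle h,\phi_n(x)\rangle=\langle h_x,\phi_n(0)\rangle$. The dual evolutions $h_x$ are uniformly bounded and Lipschitz. By the Arzel\`a-Ascoli theorem and weak nullity, these terms tend to zero uniformly in $x$.

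For $|n|\geq n_0$, consider intervals of length $T/|\xi_n|$. On such an interval the free evolution of $h$ has derivative $O(T)$, so each flux changes it by $O(T/\ell)$. By \eqref{eq:regular}, the interval contains at most $(CT/n_0+o(1))\ell$ fluxes. Moreover $|\omega_n'|\geq c|\xi_n|$ on the support of $h$. Duhamel's formula and \eqref{eq:decay} show that the average of $|\langle h,\phi_n(x)\rangle|^2$ is at most
\[
C\big(T^{-1/2}+T^4/n_0^2+T/n_0+o(1)\big)\|\phi_n(0)\|^2 .
\]
We let $\rho\to0$ and then $n_0,T,K\to\infty$, in this order, to obtain i). The high-frequency estimate also shows that
\begin{equation}\label{eq:highn}
\lim_{n\to\infty}\|\Phi(e_{\pm n}h(\pi))\|_2=0 .
\end{equation}

\smallskip
ii) Take a singular value decomposition $Y=\sum_is_iu_iv_i^*$. It has $O(L)$ terms, and
\[
\E|\langle v_i,\sigma u_i\rangle|^2\leq\E\|\Phi(u_iu_i^*)\|_\HS .
\]
With independent random signs, $\sum_i\pm u_iu_i^*$ is windowed and weakly null. So i) gives $\rho\sum_i\E\|\Phi(u_iu_i^*)\|^2_\HS\to0$, and ii) follows.

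\smallskip
iii) The bound on $\prod_j\gamma_j$ shows that the momenta of $\cK$ are tight in $\|\cdot\|_2$. So we may replace $e_n$ and $e_n^*$ by $Y_1=e_nh(\pi)$ and $Y_2=e_{-n}h(\pi)$. By \eqref{eq:highn}, it suffices to prove that $\sigma_1^*Y_1\sigma_1$ and $\sigma_2Y_2\sigma_2^*$ can be averaged separately. This is clear for independent stretches.

For a common stretch, let $K_x$ be $K$ multiplied on both sides by the propagators across $[x,bL]$. Let $Y_i(x)$ be the averaged evolution of $Y_i$ across $[0,x]$. We telescope
\[
\rho\,\E\Tr\big(Y_1(x)K_xY_2(x)K_x^*\big).
\]
It changes only at the $x_j$. There it changes by $\rho$ times the covariance, with respect to $y_j$, in the expression $\Tr(\Delta_1K_{x_j+}\Delta_2K_{x_j+}^*)$. Here $\Delta_i$ is the jump of $Y_i$ caused by the screen, and $K_{x_j+}$ does not depend on $y_j$.

The symbols of the $Y_i(x)$ are tight and bounded in every $W^{m,1}(\R)$. Hence the means of the $\Delta_i$ are $O(\ell^{-1/2})$ in Hilbert-Schmidt norm, and their kernels, centred at $y_j$, lie in a compact subset of $L^2(\R^2)$. Approximating these kernels by finite rank ones, we only have to show that
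\[
N(x)=\frac1\ell\int\dd y\;\E\,\big|\langle h_1(\pi)\delta_y,\,K_x\,h_2(\pi)\delta_y\rangle\big|^2\qquad(h_1,h_2\in C_c^\infty)
\]
is small on average over $x$.

Fix $T$ and compare $K_{x-t}$ with $K_x$ for $0\leq t\leq T$. Apart from a vanishing fraction of the points $y$, the screens in between are constant on a neighbourhood of $y$ of length $L^{1/4}$. They then cancel on the two sides of $K_x$. Writing $K_x=\sum_ne_n\phi_n(\pi)$, we are left with $\sum_n|\langle e^{-it\omega}h_{(n)},\phi_n\rangle|^2$, where
\[
h_{(n)}=h_1(\kappa+\xi_n)\overline{h_2(\kappa)},\qquad\omega=\tilde p(\kappa+\xi_n)+\tilde p(\kappa).
\]
Since $\omega''<0$, \eqref{eq:decay} bounds the average over $t$ by $CT^{-1/2}+o(1)$.
\end{proof}

\subsection{The multiple scattering series}\label{sec:series}

We return to the large cylinder and cut it along the circle $x=0$, or along the two circles $x=0$ and $x=\eps L$. Each amplitude on a cut is outgoing for one region and incoming for another; we call it a \emph{port}. Collecting the maps \eqref{eq:unitary} of the regions, we see that the amplitudes of the field satisfy
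\[
a=\cU_{\rm f}\,a+\cS_{\rm f},\qquad\cU_{\rm f}\cU_{\rm f}^*+\cS_{\rm f}\cS_{\rm f}^*=1 .
\]
Set $W=\Pi a$, $\cU=\Pi\,\cU_{\rm f}\Pi$ and $\cS=\Pi\cS_{\rm f}$. The family $W$ is tame, and Lemma \ref{lem:ball} ii) gives
\begin{equation}\label{eq:W}
W=\cS+\cU W .
\end{equation}

\begin{proposition}[Multiple scattering series]\label{pro:series}\mbox{}
\begin{enumerate}[i)]
\item $W=\sum_{n\geq0}\cU^n\cS$. The series is orthogonal, it converges in $\|\cdot\|_2$, and $\|W\|_2^2=\tr\Pi$.
\item Let $X$ be as in \eqref{eq:QX} if there are two cuts, and let $X=X^{++}$ if there is one. Then $\tr(X\,\cU^n\cS D\cS^*\cU^{*m})=0$ for all $n,m\geq0$. The same holds with $D$ replaced by $1$.
\end{enumerate}
\end{proposition}

To prove this we isolate some randomness near the cuts. Around each cut we take a \emph{buffer} of half-width $bL$, and divide it by horizontal lines into \emph{cells} $J$ of height $\delta L$, with $1/\delta\in\mathbb N$. Let $\mathfrak F$ be the $\sigma$-algebra generated by $E$ and by everything except the positions of the ordinates within their cells. Given $\mathfrak F$, these ordinates are independent and uniform. All holonomies outside the open cells are $\mathfrak F$-measurable, and we fix an $\mathfrak F$-measurable gauge there.

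Let $\Sigma$ and $\cS'$ be the analogues of $\cU$ and $\cS$ for the regions with the buffers removed. They are $\mathfrak F$-measurable. Let $\tau_\out$ propagate from the cuts to the edges of the buffers, and $\tau_\inn$ from the edges to the cuts.

Gluing the horizontal sides of a cell gives a small cylinder as in \S\ref{sec:avg}. Using its propagators, with $\tilde p=p$ on the support of a cutoff $\chi$, we define unitaries $U_\out$ and $U_\inn$. They are the versions of $\tau_\out$ and $\tau_\inn$ which are block diagonal with respect to the cells. Then
\[
U=U_\out U_\inn=\bigoplus_JU_J
\]
crosses the buffers in both directions, and the $U_J$ are independent given $\mathfrak F$.

We write $\approx$ when the error vanishes in the iterated limit $\rho\to0$, $b\to0$, $\chi\uparrow\Pi$, $\delta\to0$, taken in this order. For operators the error is measured in $\|\cdot\|_2$.

\begin{lemma}[Decoupling]\label{lem:dec}
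We have $\cU\cU^*+\cS\cS^*=\Pi$. Moreover,
\[
U_\out\Pi\approx\tau_\out\Pi,\qquad\cU\approx U_\inn\Sigma U_\out,\qquad\cS D\cS^*\approx U_\inn ZU_\inn^*,
\]
where $Z=\Pi Z\Pi$ is uniformly bounded and $\mathfrak F$-measurable.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:ball} to the solution operator of a region. By i), its amplitudes $\Pi a$ on the cut and on the edge of the buffer are related by $\tau^\pm$, up to errors which vanish in measure as $b\to0$. By ii), the non-propagating amplitudes on the edge do not contribute. Hence
\[
\Pi\,\cU_{\rm f}-\tau_\inn\Sigma\tau_\out\to0,\qquad\cS-\tau_\inn\cS'\to0\qquad(b\to0).
\]
The convergence holds in measure, and so in $\|\cdot\|_2$. In particular $\Pi\,\cU_{\rm f}(1-\Pi)$ is null, which gives the first identity.

Using buffers of half-width $2b$, we see that $\cS$ is small on functions supported in them. So we may take $Z=\cS'D'\cS'^*$, where $D'$ is the compression of $D$ to the complement of these larger buffers. It is $\mathfrak F$-measurable because $D$ is local.

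By summing jumps, replacing $p$ with $\tilde p$ changes $\tau^\pm\chi$ by $O(b)$ in $\|\cdot\|_1$. Finally, let $\zeta(\rho y)$ be smooth and supported in the interior of the arc of $J$, and let $\pi^J$ be the momentum on the small circle. The kernel of $\tilde p(\pi)$ decays rapidly and $\tilde p'$ is bounded, so
\[
\|\tilde p(\pi_x)\zeta-\zeta\tilde p(\pi_x^J)\|+\|[\tilde p(\pi_x^J),\zeta]\|\leq C_\zeta\,\rho .
\]
On the range of $\zeta$, the two propagators therefore differ by at most $C_\zeta b$. Since $\|(1-\sum_J\zeta_J)\Pi\|_2$ can be made arbitrarily small, the remaining claims follow.
\end{proof}

The same commutator estimate shows that $(1-h(\pi^J))\one_J\Pi$ is null if $h=1$ near $[-k,k]$. So the cell blocks of an operator $\Pi Y\Pi$ are windowed up to negligible errors.

For $|w|\leq\frac14$ set
\[
\sL=(1-wU\Sigma)^{-1},\qquad\sR=(1-w\Sigma U)^{-1},\qquad\sG=\sL U=U\sR .
\]
A superscript $J$ means that $U_J$ is replaced by $0$. The first return operator $K_J=w\one_J\Sigma\sL^J\one_J$ is independent of $U_J$ given $\mathfrak F$, and $\|K_J\|\leq\frac13$. The resolvent identity gives
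\begin{equation}\label{eq:cavity}
\one_J\sR=(1-K_JU_J)^{-1}\one_J\sR^J,\qquad\sL\one_J=\sL^J\one_J(1-U_JK_J)^{-1},\qquad\sG=\sG^J+\sL^JU_J\one_J\sR .
\end{equation}

\begin{lemma}[No return]\label{lem:return}
For each $w$ we have $\mathfrak r:=\sum_J\|K_J\|_2^2\approx0$.
\end{lemma}

\begin{proof}
Let $\cG=(1-w\,\cU)^{-1}-1$. Push the measure $\rho\,\E|\cG(y,y')|^2\dd y\,\dd y'$, summed over pairs of ports on the same cut, forward to the variable $r=\rho(y-y')\in\R/\mathbb Z$. Let $\mu$ be its weak limit. It is a finite measure, independent of $b$, $\chi$ and $\delta$.

Let $\widetilde\cG$ be the analogue of $\cG$ for $U_\inn\Sigma U_\out$, and let $\cG_{\rm d}$ be its block diagonal part. By \eqref{eq:cavity},
\[
\cG_{\rm d}=(1-\cK)^{-1}\cK,\qquad\cK=\bigoplus_JU_\inn K_JU_\out .
\]
Thus $\cK=1-(1+\cG_{\rm d})^{-1}$, with $\|\cG_{\rm d}\|\leq\frac13$. The function $e_n=e^{2\pi in\rho y/\delta}$ therefore satisfies
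\[
\|[e_n,\cK]\|_2^2\leq C\|[e_n,\cG_{\rm d}]\|_2^2\leq C\mu\big(\{0<|r|\leq\delta\}\big)+C\|\cG-\widetilde\cG\|_2^2 .
\]
A possible atom of $\mu$ at $0$ does not contribute, because the commutator has the factor $e_n(y)-e_n(y')$. By Lemma \ref{lem:avg} iii), the left-hand side tends to $2\|\cK\|_2^2=2\mathfrak r$ as $n\to\infty$. The right-hand side is $\approx0$ by Lemma \ref{lem:dec}.
\end{proof}

In the next lemma, a prime on $\sG,\sL,\sR,K_J$ or $\mathfrak r$ refers to a second parameter $|w'|\leq\frac14$. Let $\Phi_J$ be the average of $Y\mapsto U_JYU_J^*$ given $\mathfrak F$.

\begin{lemma}[Ladder identity]\label{lem:ladder}
Let $Y=\Pi Y\Pi$ be $\mathfrak F$-measurable, with $\rho\,\E\Tr|Y|^2\leq C$. Set
\[
\Psi(Y)=\tr(Y\sG Z\sG'^*),\qquad Y_1=\bigoplus_J\Phi_J^*(\one_JY\one_J).
\]
Then, with a constant depending only on $C$,
\[
\Psi(Y)=\tr(Y_1Z)+w\bar w'\,\Psi(\Sigma^*Y_1\Sigma)+O\big((\mathfrak r+\mathfrak r')^{1/2}\big).
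\]
\end{lemma}

\begin{proof}
All terms are continuous in the normalized trace norm, so by truncation we may assume that $Y$ is uniformly bounded. We write $\sim$ for equality up to the stated error. By \eqref{eq:cavity}, the errors below are bounded either by $C\sum_J\|Y\one_J\|_2(\|K_J\|_2+\|K'_J\|_2)$, or by $\|Y\|_2$ times the errors in
\begin{equation}\label{eq:glob}
\sum_J\one_J\sR^J\sim\sR,\qquad\sum_J\sL^J\one_J\sim\sL,\qquad\sum_JU_J\one_J\sR^J\sim\sG .
\end{equation}
The errors in \eqref{eq:glob} are $O(\mathfrak r^{1/2})$ in $\|\cdot\|_2$.

Inserting $\sum_J\one_J$ after $Y$, we get
\[
\Psi(Y)\sim\sum_J\tr\Big(YU_J\one_J\sR^JZ\big(\sG'^J+\sL'^JU_J\one_J\sR'^J\big)^*\Big).
\]
The terms with $\sG'^J$ contain $U_J$ once, and vanish by Lemma \ref{lem:avg} ii). In the other terms we average over $U_J$ and then use \eqref{eq:glob}. With $B_J=\one_J\sR^JZ\sR'^{J*}\one_J$, this gives
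\begin{equation}\label{eq:mid}
\Psi(Y)\sim\sum_J\tr\big(\sL'^*Y\,\Phi_J(B_J)\big),\qquad\sL'=1+w'\sG'\Sigma .
\end{equation}

We claim that the term $\sG'\Sigma$ does not contribute. By \eqref{eq:glob}, $(\sG'\Sigma)^*Y$ can be replaced by a finite sum of operators $Z_1U_{J'}^*Z_2$. Here $Z_1=\Sigma^*\sR'^{J'*}$ and $Z_2=\one_{J'}Y$ are independent of $U_{J'}$. It suffices to show that $\Phi_J^*$ maps each of these operators to a null one.

On each pair of ports, $\Phi_J^*$ has the form $A\mapsto\E'[\sigma A\sigma']$. Here $\sigma$ is a propagator of the cell, $\sigma'$ is unitary, and $\E'$ averages over a fresh copy of the cell. Let $A_1,\dots,A_M$ be the relevant blocks of $Z_1U_{J'}^*Z_2$, built with the same $Z_1,Z_2$ and with independent copies of $U_{J'}$. Put $V_i=\E'[\sigma A_i\sigma']$. The common factor $Z_2$ has rank $O(L)$, so the Cauchy-Schwarz inequality gives
\[
\big(M\|V_1\|_2^2\big)^2=\Big|\tr\sum_iV_i^*\sigma A_i\sigma'\Big|^2\leq C\sum_{i,j}\tr\big(V_i^*\,\Phi(A_iA_j^*)\,V_j\big).
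\]
For $i\neq j$, the operator $A_iA_j^*$ is weakly null by Lemma \ref{lem:avg} ii), so $\Phi(A_iA_j^*)$ is null by i). The right-hand side is thus at most $CM$. Since $M$ is arbitrary, $V_1$ is null, which proves the claim.

Now \eqref{eq:mid} and \eqref{eq:glob} give $\Psi(Y)\sim\tr(Y_1\sR Z\sR'^*)$. Expand $\sR=1+w\Sigma\sG$ and $\sR'=1+w'\Sigma\sG'$. The terms containing only one of $\sG$ and $\sG'$ are $\sim0$, by \eqref{eq:glob} and Lemma \ref{lem:avg} ii). The other two terms are those in the statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:series}]
ii) Define $X_b$ like $X$, but using only the fluxes outside the buffers, and starting the propagators at the edges of the buffers. It is $\mathfrak F$-measurable, and $\rho\,\E\Tr|X_b|^2\leq C$ by Lemma \ref{lem:palm}. Moreover, $\|X-\tau_\out^*X_b\tau_\out\|_1\to0$ as $b\to0$. By Lemma \ref{lem:dec},
\begin{equation}\label{eq:gen}
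\tr\Big(X(1-w\,\cU)^{-1}\cS D\cS^*\big((1-w'\cU)^{-1}\big)^*\Big)\approx\Psi(X_b).
\end{equation}
The blocks $X_b^{+-}$ and $X_b^{-+}$ connect different buffers, so they do not enter $(X_b)_1$. The cell blocks of $X_b^{++}$ and $X_b^{--}$ are weakly null. Indeed, their traces against $e_nh(\pi^J)$ are sums of $O(L)$ bounded martingale differences.

Hence $(X_b)_1$ vanishes by Lemma \ref{lem:avg} i), and $\Psi(X_b)\approx0$ by Lemmas \ref{lem:return} and \ref{lem:ladder}. The left-hand side of \eqref{eq:gen} does not depend on $b,\chi,\delta$, so it is zero. Expanding in $w$ and $\bar w'$ proves ii). We have only used that $D$ is bounded and local.

i) Take $D=1$ and replace $X$ and $X_b$ by $\Pi$ in \eqref{eq:gen}. Iterating Lemma \ref{lem:ladder} shows that the left-hand side depends only on the product $w\bar w'$. Therefore the operators $\cU^n\cS$ are mutually orthogonal. By Lemma \ref{lem:dec},
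\[
\|\cU^n\cS\|_2^2=\|\cU^n\Pi\|_2^2-\|\cU^{n+1}\Pi\|_2^2 .
\]
In view of \eqref{eq:W}, it remains to prove that $\|\cU^n\|_2\to0$.

Let $P_c\leq\Pi$ be the spectral projection of $\Pi-\cU^*\cU$ on $[0,c^2]$. Let $u$ be the solution operator of the regions, with $\phi=0$. By \eqref{eq:unitary}, $\|\sqrt\eta\,uP_c\|\leq c$. Consider a port, say $a^+$ at $x=0$, and fix a small $\eps'>0$. By Caccioppoli's inequality, there is a circle $x\in(1,\eps'L)$ on which $\|\chi a^+(x)P_c\|_2^2\leq Cc^2/\eps'$.

By Lemma \ref{lem:ball}, $\chi a^+(x)-\tau^+(x,0)\chi a^+(0)$ is small in measure when $\eps'$ is small, uniformly in $x$. Letting $c\to0$ and then $\eps'\to0$, we find that the component of $\chi P_c$ on this port tends to zero. This holds for every port and cutoff, so $\tr P_c\to0$.

Thus $\Pi-\cU^*\cU$ is injective in the limit algebra compressed by $\Pi$. So is $\Pi-\cU\cU^*$, which has the same distribution. The decreasing limit $\mathcal Q$ of $\cU^{*n}\cU^n$ satisfies $\cU^*\mathcal Q\,\cU=\mathcal Q$. Hence $\tr\mathcal Q(\Pi-\cU\cU^*)=0$, and $\mathcal Q=0$.
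\end{proof}

\subsection{Molecular chaos}\label{sec:chaos}

Let $H_\alpha$ be the operator with one flux at the origin, and $H_0=-\Delta$. For $c=\sum_lc_le^{il\theta}$ define, in polar coordinates,
\[
\mathcal V_\alpha c=\sum_lc_l\,(-1)^le^{-i\pi|l+\alpha|/2}J_{|l+\alpha|}(kr)\,e^{il\vartheta},
\]
so that $\mathcal V_\alpha\mathcal V_\alpha^*=4\pi\,\delta(H_\alpha-E)$. In a half-plane $|\vartheta-\vartheta_0|<\frac\pi2$, with $\mu=\pm\nu$, Sommerfeld's integral reads
\[
J_\nu(kr)e^{i\mu\vartheta}=\int_{|\theta-\vartheta_0|<\pi/2}\frac{\dd\theta}{2\pi}\,e^{i\mu\theta}\Big(e^{-i\pi\nu/2}e^{ikr\cos(\theta-\vartheta)}+e^{i\pi\nu/2}e^{-ikr\cos(\theta-\vartheta)}\Big)+\text{evanescent waves}.
\]
Hence, in each of the half-planes $\pm x>0$, the incoming plane waves of $\mathcal V_\alpha c$ have density $c$ and the outgoing ones have density $S_\alpha c$, up to smooth gauge phases. This proves \eqref{eq:S}. It also shows that the functional \eqref{eq:Cj} takes the form
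\begin{equation}\label{eq:M}
C_j(\mathcal V_\alpha c)=\langle M,c\rangle,\qquad|M|^2=p\,|m^\pm|^2(k\sin\theta)\quad\text{for }\pm\cos\theta>0 .
\end{equation}
Up to the factor $k^{1/2}$, $M$ is an arbitrary smooth function vanishing near $\theta=\pm\pi/2$.

We next define the local limits of the field $u$. Let $g\in L^2(\R^2)$ have compact support. We transplant it near a flux of intensity $\alpha$, in a gauge where $H=H_\alpha$ locally, and call the result $g_j$. If another flux is too close, which has vanishing probability, we set $g_j=0$. There are operators $0\leq\Gamma_\alpha(\hat x,E)\leq1$ on $L^2(S^1)$ such that
\begin{equation}\label{eq:Gamma}
\lim\rho\,\E\sum_{j:\,\alpha_j=\alpha}\int\dd E\;\varphi(\rho x_j,E)\,\langle g_j,uDu^*g_j\rangle=\mathfrak p_\alpha\int\dd\hat x\,\dd E\;\varphi\,\langle\mathcal V_\alpha^*g,\Gamma_\alpha\mathcal V_\alpha^*g\rangle
\end{equation}
for $\varphi\in C_c(\R\times(0,\infty))$. Indeed, for $D=1$ this holds with $\Gamma_\alpha=1$, by $uu^*=4\operatorname{Im}(H-z)^{-1}$ and the locality principle. For $0\leq D\leq1$ the limiting form is dominated by that one. It commutes with multiplication by functions of $(\hat x,E)$, so it is decomposable.

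Replacing the sum over the fluxes by an average over all base points, we obtain $\Gamma_0$ in the same way. This limit is invariant under translations of $g$. So $\Gamma_0$ is multiplication by a function $0\leq f(\hat x,E,\theta)\leq1$.

These limits extend to test functionals and to their summable combinations. By the proof of Lemma \ref{lem:reg}, $\mathsf t(u)=\langle g_1+Eg_2,u\rangle+O(\sqrt\eta)$ when no other flux is nearby, with $g_i$ independent of the configuration. The exceptional configurations are negligible by the same lemma.

\begin{proposition}[Molecular chaos]\label{pro:chaos}
For every intensity $\alpha$ and almost every $(\hat x,E)$, the operator $\Gamma_\alpha$ is multiplication by $f$.
\end{proposition}

\begin{proof}
The estimates below are uniform in the position of the slab, since moving the slab amounts to translating $D$.

By stationarity and the case $D=1$ above, $\rho\,\E\|ma^\pm(x)\|^2_\HS\to\tr|m|^2$ for every cutoff $m$. So \eqref{eq:Fatou} gives $\|mW^\pm\|_2^2\leq\tr|m|^2$ on each port. Since $\|W\|_2^2=\tr\Pi$, all these inequalities are equalities. Applying \eqref{eq:Fatou} to $D$ and to $1-D$, we get
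\begin{equation}\label{eq:Scheffe}
\|mW^\pm D^{1/2}\|_2^2=\lim\rho\,\E\|ma^\pm D^{1/2}\|_\HS^2 .
\end{equation}

Let $Y$ be a finite combination of the terms $\cU^n\cS$. Proposition \ref{pro:series} ii) says that
\[
\|\cF YD^{1/2}\|_2^2=\tr(QYDY^*),\qquad Q=Q^+\oplus Q^- ,
\]
and similarly for $\cF^+$ or $\cF^-$ when there is only one cut. The same holds with $D=1$. By \eqref{eq:Q}, these identities extend to $\|\cdot\|_2$-limits of such $Y$.

Now let $W=(W^+(0),W^-(\eps L))$. Let $W_N$ be the corresponding pair of partial sums with $N$ terms, each computed with a single cut. Then $\|W_N\|\leq CN$, and $r_N=\|W-W_N\|_2\to0$ independently of $\eps$. The identities with one cut give
\[
\|\cF(W-W_N)\|_2\leq C\sqrt\eps\,r_N .
\]
The identity with two cuts and \eqref{eq:Q} give
\begin{equation}\label{eq:FW}
\eps^{-1}\|\cF WD^{1/2}\|_2^2=\mathfrak p_\alpha\sum_\pm\|m^\pm W^\pm D^{1/2}\|_2^2+O(\eps N^2+r_N).
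\end{equation}

Let $V$ be obtained from $\cF W_ND^{1/2}$ by deleting the singular values larger than $\eps^{-1/4}$. Since $\|\cF\|_4^4\leq C\eps$,
\[
\|V-\cF WD^{1/2}\|_2\leq C\sqrt\eps\,(r_N+N^2\eps^{1/4}).
\]
By Lemma \ref{lem:palm},
\[
\|V\|_2\,\|\cC D^{1/2}\|_2\geq\operatorname{Re}\tr(V^*\cF WD^{1/2})-C\eps^{5/4}.
\]
We let $\eps\to0$ and then $N\to\infty$, and use \eqref{eq:Fatou}, \eqref{eq:Scheffe} and \eqref{eq:FW}. This yields
\[
\lim\frac\rho\eps\,\E\sum_{\substack{x<x_j<x+\eps L\\ \alpha_j=\alpha}}\|C_jD^{1/2}\|^2\geq\mathfrak p_\alpha\lim\rho\,\E\Big(\|m^+a^+(x)D^{1/2}\|_\HS^2+\|m^-a^-(x+\eps L)D^{1/2}\|^2_\HS\Big)-o_\eps(1)
\]
for any choice of $x=x_\rho$, with an error independent of that choice.

We may therefore integrate against $\rho\varphi(\rho x)\dd x$ with $\varphi\geq0$, and let $\eps\to0$. The interval $I$ is arbitrary, so \eqref{eq:M} and \eqref{eq:Gamma} give $\langle M,\Gamma_\alpha M\rangle\geq\langle M,fM\rangle$ almost everywhere, for a dense set of $M$. Thus $\Gamma_\alpha\geq f$. The same argument for $1-D$ gives $1-\Gamma_\alpha\geq1-f$.
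\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Proposition \ref{pro:cyl}]
\emph{The equation for $f$.} Let $\chi$ be a real cutoff and put $F(\theta)=\chi^2(k\sin\theta)\one_{\{\cos\theta>0\}}$. We differentiate $\rho\|\chi a^+(x)D^{1/2}\|_\HS^2$ in $x$, and test against a smooth compactly supported function of $(\hat x,E)$. The quantity itself converges to $\int k\cos\theta\,Ff\,\dd\theta/2\pi$. Its derivative has three parts.

First, consider the jump at a flux. By the kernel computation leading to \eqref{eq:jump}, it is a summable combination of products of two test functionals. On the solution $\mathcal V_\alpha c$, with $c$ a trigonometric polynomial, this quadratic form equals
\[
\|\chi a^+(0+)\|^2-\|\chi a^+(0-)\|^2=\langle c,(S_\alpha^*FS_\alpha-F)c\rangle .
\]
To see this on the line $x=0$, cut off the Cauchy data at $|y|\sim R$. They are $O(|y|^{-1/2})$, so the commutator errors vanish as $R\to\infty$. By Proposition \ref{pro:chaos} and \eqref{eq:coll}, the jumps contribute $\frac12\int f\,\mathcal LF\,\dd\theta/2\pi$ per unit of $\hat x$.

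Between the fluxes, we insert $(H-E)u=i\eta u+2\sqrt\eta$ in the equation for $\chi a^+$. The term $i\eta u$ gives the second part, which contributes $-\frac\lambda2\int Ff\,\dd\theta/2\pi$.

The third part is linear in $D$ and in $(H-\bar z)^{-1}$. After integration in $E$, the resolvent becomes a function of $H$ which converges uniformly, also when multiplied by $1+H$. By Lemma \ref{lem:reg} and the locality principle, we may compute the limit without fluxes, replacing $D$ by the multiplier $f_0$. The result is
\[
2\lambda\operatorname{Re}\ i\int\frac{\dd\boldsymbol\xi}{(2\pi)^2}\,\frac{\chi^2(\xi_2)\,f_0}{|\boldsymbol\xi|^2-E+i0}\;\frac{p+\xi_1}{2p}=\frac\lambda2\int Ff_0\,\frac{\dd\theta}{2\pi}.
\]

Using also $a^-$, and polarizing in $\chi$, we conclude that
\begin{equation}\label{eq:res}
\lambda f+2k\cos\theta\,\partial_{\hat x}f-\mathcal L^*f=\lambda f_0
\end{equation}
in the sense of distributions, away from $\theta=\pm\pi/2$.

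These two directions carry no defect. Let $\bar f\in L^\infty(S^1)$ be $f$ tested in $(\hat x,E)$. Then $\mathcal L^*\bar f$ is a bounded function plus a distribution supported at $\pm\pi/2$. The symbol of $\mathcal L^*$ is $-c|m|-ic'm$ with $c>0$. Derivatives of Dirac masses are excluded, because $\bar f\in L^2$. A Dirac mass would give $\bar f$ a logarithmic singularity, so it is excluded too.

Hence \eqref{eq:res} holds everywhere. Its bounded solution is unique, as one sees by testing against the resolvent of the limit process applied to a smooth compactly supported function. Therefore
\[
f=\lambda\int_0^\infty e^{-\lambda t}f_t\,\dd t .
\]

\emph{Return to the time domain.} By Plancherel's theorem,
\[
\lambda\int_0^\infty e^{-\lambda t}e^{-itH/\rho}De^{itH/\rho}\,\dd t=\frac1{4\pi}\int_\R uDu^*\,\dd E .
\]
The vectors $\beta(H)\delta_{\mathbf w}$ are bounded in $L^2$, by Kato's inequality. At a typical point $\mathbf w$ they converge to their free counterparts, and their spectral support is compact. So the definition of $f$ shows that the Laplace transform of $g_\rho$ converges to that of the claimed limit. This holds for all $\lambda>0$, and the limit does not depend on the sequence or the ultrafilter.

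It remains to prove that $g_\rho$ is Lipschitz, uniformly in $\rho$. Let $\zeta$ have bounded derivatives, equal $1$ within distance $|\sv|+1$ of the fluxes, and vanish beyond distance $|\sv|+2$. Since $T_\sv$ commutes with $H$ away from the fluxes,
\[
[H,B]=\beta(H)[H,\zeta\varphi T_\sv]\beta(H)+\beta(H)[H,(1-\zeta)\varphi]T_\sv\beta(H).
\]
The restrictions of $\beta(H)$, $H\beta(H)$ and $\mathbf P\beta(H)$ to unit squares have bounded Hilbert-Schmidt norms. The coefficients above are $O(1)$ on $O(L)$ squares on average, and $O(\rho)$ on $O(L^2)$ squares. Hence $\E\Tr|[H,B]|\leq CL$, and $|g_\rho'|\leq C$. Convergence of the Laplace transforms now implies pointwise convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By density and rotation invariance, we may take $\psi_0\in C_c^\infty(\R^2)$ and $\mathbf q=(q,0)$. The locality principle gives
\[
\E\|(1-\beta(H))\psi^\rho(0)\|^2\to\|(1-\beta(-\Delta))\psi_0\|^2 .
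\]
So it suffices to prove the statement for $\beta(H)\psi^\rho(t)$, with the weight $\beta(|\boldsymbol\Xi_0|^2)^2$ on the right-hand side.

A dilation of the plane by a factor $\varsigma$ multiplies the density by $\varsigma^{-2}$ and the momenta by $\varsigma^{-1}$, and it leaves the kinetic time unchanged. We may thus assume that $2t\sqrt E<\frac18$ on the support of $\beta$. Then, up to $O(\rho^\infty)$, the operator $\beta(H)e^{-itH/\rho}$ is a superposition of the operators $\cos(t'\sqrt H)$ with $|t'|\leq L/4$. Consequently, we may replace the plane by the cylinder.

By translation invariance, $g_\rho(t)$ is the expectation of $\varphi_*(\rho x)T_\sv$ in the state $\beta(H)\psi^\rho(t)$, where $\varphi_*=\int\varphi(\cdot+w)h_0(w)\,\dd w$. Multiples of such functions are dense in $C_0(\R)$. So Proposition \ref{pro:cyl} gives the desired convergence with any function in $C_0(\R)$ in place of $e^{iq\hat x}$. By finite propagation speed, $\rho x$ stays in a fixed compact set up to a negligible error. We may therefore take $e^{iq\hat x}$ itself.
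\end{proof}

\end{document}
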